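\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{statement}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\G{GL_n(\R((t)))}
\def\Un{(U_n)_{\geq 0}}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Total positivity in loop groups: an Edrei--Thoma theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the totally positive elements of the formal loop group $GL_n(\R((t)))$ for every $n\geq 2$. The unipotent ones are given, each exactly once, by an explicit formula. Its parameters are $n+1$ sequences of zeroes and poles, weights attached to $n-1$ of these sequences, and finitely many constants. This extends the Edrei--Thoma theorem, which is the case $n=1$.

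In particular we determine the regular matrices, which the canonical form of Lam and Pylyavskyy leaves undescribed. We also show that the doubly entire totally nonnegative matrices are exactly the product integrals of Chevalley generators.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Call a real matrix, finite or infinite, {\it totally nonnegative} (TNN) when it has no negative minor.

\subsection{Total positivity in loop groups}
The {\it unfolding} of a matrix $X(t)=\sum_m X_mt^m$ of formal Laurent series is the block Toeplitz matrix with $X_{b-a}$ in block position $(a,b)\in\Z^2$. Following Lam and Pylyavskyy \cite{LP1}, we say that $X(t)$ is TNN if its unfolding is. They reduce the study of the TNN elements of $\G$ to the semigroup $U_{\geq0}$ of those whose unfolding is upper unitriangular. Such a matrix is {\it totally positive}, written $X\in U_{>0}$, if every minor which is not forced to vanish by triangularity is positive.

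The elements of $U_{\geq0}\setminus U_{>0}$ have rational entries. They are described in \cite{LP1} and parametrized in \cite{LP3}. The purpose of this paper is to parametrize $U_{>0}$.

\subsection{Totally positive functions}
By a {\it canonical product} we mean a function $P_\Lambda(t)=\prod_{x\in\Lambda}(1+t/x)$, where $\Lambda$ is a possibly empty multiset of positive numbers with $\sum_{x\in\Lambda}1/x<\infty$. For $n=1$ the classification is the following.

\begin{theorem}[Edrei--Thoma theorem \cite{ASW,E,Th}]\label{T:ET}
A non-zero $f\in\R((t))$ is TNN if and only if
$$f(t)=c\,t^pe^{\gamma t}\,P(t)/Q(-t),$$
where $c>0$, $p\in\Z$, $\gamma\geq0$, and $P,Q$ are canonical products.
\end{theorem}

\subsection{Canonical form}
For $n>1$ the factors $1+t/x$ and $1/(1-t/x)$ are replaced by matrices called {\it whirls} and {\it curls}, and one has in addition the Chevalley generators $e_i(a)$. The main results of \cite{LP1}, Theorems 8.3 and 8.8 there, factor each $X\in U_{\geq0}$ as
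\begin{equation}\label{E:canon}
X=ZYW,\qquad Y=AVB.
\end{equation}
Here $Z$ and $W$ are uniquely determined, possibly infinite, products of non-degenerate curls and whirls. The matrix $Y\in U_{\geq 0}$ is {\it doubly entire}: it and its inverse have entire entries. The factors $A$ and $B$ are limits of products of Chevalley generators; they are analyzed, and shown to be unique, in \cite{LP2}. The factor $V$ is {\it regular}, which means roughly that nothing more can be split off.

These results do not say what the regular matrices are. For $n=1$, this is the gap between the theorem of Aissen, Schoenberg and Whitney \cite{ASW} and Theorem \ref{T:ET}. The classification problem was also studied in \cite{DMS}; see the survey \cite{L}.

\subsection{Spectral parameters}
Let $C_k$ be the lower left $k\times k$ minor of the $n\times n$ matrix $X(t)$. For $n\geq2$ and $X\in U_{>0}$ we show that
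\begin{equation}\label{E:corner}
C_k(t)=\frac{F_k((-1)^{k-1}t)}{F_0(-t)},\qquad F_k(t)=\tau_k\,t^{\min(k,n-k)}P_{\Lambda_k}(t)\qquad(0\leq k\leq n).
\end{equation}
The zeroes thus alternate between the two real half-lines, and there is no exponential factor. To recover $X$ one also needs a positive weight at each point of $\Lambda_1,\dots,\Lambda_{n-1}$, and two elements of the semigroup $\Un$ of TNN upper unitriangular matrices in $GL_n(\R)$. Our main result (Theorem \ref{T:main}) is that these parameters are free, up to convergence conditions.

\begin{statement}[Edrei--Thoma theorem for loop groups]
Let $n\geq2$. An explicit formula $X=u\,\Phi(\sigma)\,v$ gives a bijection between $U_{>0}$ and the triples $(u,\sigma,v)$ in which $u,v\in\Un$, and $\sigma$ consists of
\begin{enumerate}
\item multisets $\Lambda_0,\Lambda_n$ and infinite sets $\Lambda_1,\dots,\Lambda_{n-1}$ of positive numbers, each with $\sum_{x\in\Lambda_k}1/x<\infty$;
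\item positive numbers $\tau_k=\tau_{n-k}$, with $\tau_0=1$;
\item for $1\leq k<n$, a function $\lambda_k:\Lambda_k\to\R_{>0}$ such that
$$\sum_{x\in\Lambda_k}\frac1x\left(\lambda_k(x)+\frac{F_{k-1}(x)F_{k+1}(x)}{\lambda_k(x)\,F_k'(-x)^2}\right)<\infty.$$
\end{enumerate}
\end{statement}

The regular matrices other than the identity are those for which $u,v,\Lambda_0,\Lambda_n$ are trivial and two explicit series diverge (Theorem \ref{T:regular}).

\subsection{Product integrals}
By the theorem of Loewner and Whitney \cite{Lo,Wh}, the semigroup $\Un$ is generated by Chevalley generators. The doubly entire matrices satisfy a continuous version of this statement (Theorem \ref{T:integral}). Write $e_i(a)=1+a\xi_i$.

\begin{statement}[Product integrals]
Let $n\geq2$. The doubly entire elements of $U_{\geq0}$ are exactly the values $Y(T)$ of the solutions of
$$Y'(s)=Y(s)\sum_{i=1}^nh_i(s)\,\xi_i,\qquad Y(0)=1,$$
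where $h_1,\dots,h_n$ are nonnegative measurable functions on $[0,T]$ with sum $1$.
\end{statement}

By \eqref{E:canon}, every element of $U_{\geq0}$ is therefore a product of curls, times a product integral, times a product of whirls. The product integral takes the place of $e^{\gamma t}$.

\subsection{Strings, Nikishin systems, and zastava}
The proof has two halves. Gaussian elimination over $\R((t))$ preserves total nonnegativity if one changes the sign of $t$ at each step. This lets us apply Theorem \ref{T:ET}, which we use and do not reprove, to every pivot, and it produces the parameters. For the converse we match finite sets of parameters with cells of the polynomial loop group by a connectedness argument, and then pass to a monotone limit.

Several ingredients come from earlier work. The TNN matrices of size $2\times1$, or infinite Hurwitz matrices, were classified by Dyachenko \cite{Dy}, and Lemma \ref{L:ratio} is essentially part of his Theorem 1.4. Rectangular TNN matrices are studied in \cite{AW} under the name of fully interlacing matrices. For $n=2$ a product integral is the monodromy matrix of a Krein string, and the doubly entire case of our results is a form of the inverse spectral theory of Krein and de Branges \cite{KK2,dB}. The iterated Cauchy transforms in the definition of $\Phi$ are variants of Nikishin systems \cite{Ni}. Such transforms appear in the inverse problems for discrete third order strings solved by Lundmark and Szmigielski \cite{LS1,LS2}, and together with total positivity in \cite{DL}. Zeroes and residues are standard coordinates on zastava spaces, which are related to Richardson varieties in the affine flag variety in \cite{FKR}. We know of no earlier description of $U_{>0}$, or of the regular matrices, for $n\geq3$.

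\section{Spectral data}\label{sec:data}

\subsection{Notation}
Fix $n\geq2$. We write $X_{ij}(t)$ and $[I|J]$ for the entries and minors of $X(t)$, with rows and columns taken in increasing order. We write $x_{i,j}$ and $\Delta_{I,J}(X)$ for those of the unfolding, so that $X_{ij}(t)=\sum_mx_{i,j+mn}t^m$. Put $I_k=\{n-k+1,\dots,n\}$ and $J_k=\{1,\dots,k\}$. Then $C_k=[I_k|J_k]$.

The definition of TNN applies to rectangular matrices as well. Submatrices, products, and coefficientwise limits of TNN matrices are TNN. By Theorem \ref{T:ET}, a non-zero entry of a TNN matrix is meromorphic on $\C$, with zeroes only in $(-\infty,0]$ and poles only in $[0,\infty)$.

For $i<n$ let $\xi_i$ be the matrix unit in position $(i,i+1)$, and let $\xi_n$ be $t$ times the matrix unit in position $(n,1)$. The Chevalley generators, whirls, curls, and the shift matrix are
$$e_i(a)=1+a\xi_i,\quad M(\mathbf a)=1+\sum_ia_i\xi_i,\quad N(\mathbf a)=\Big(1-\sum_ia_i\xi_i\Big)^{-1},\quad S=\sum_i\xi_i,$$
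with nonnegative parameters. A whirl or curl is non-degenerate if all $a_i>0$. Transposing the unfolding of $e_i(a)$ gives that of $f_i(a)$.

Let $w_0$ be the antidiagonal permutation matrix and let $K=\diag(1,-1,1,\dots)$. We use two anti-automorphisms,
$$X^*=w_0X^\top w_0,\qquad X^{-c}(t)=K\,X((-1)^nt)^{-1}K.$$
The first reflects the unfolding in an antidiagonal, so it preserves $U_{\geq0}$, $U_{>0}$ and $\Un$. We need the following results, which we number as in the arXiv versions.

\begin{theorem}[{\cite[Theorem 4.2, Lemma 4.5, Theorem 5.7]{LP1}}]\label{T:LP1}\
\begin{enumerate}
\item Each TNN element of $\G$ can be written uniquely as $GS^kY$, where $G$ is a product of a positive constant diagonal matrix and generators $f_i(a)$, $k\in\Z$, and $Y\in U_{\geq0}$.
\item If $X\in U_{\geq0}$ then $X^{-c}\in U_{\geq0}$.
\item Each $X\in U_{\geq0}\setminus U_{>0}$ is a finite product of whirls and curls, and so has rational entries.
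\end{enumerate}
\end{theorem}

In (1), the product is totally positive exactly when $Y$ is \cite[Proposition 5.12]{LP1}. So a classification of $U_{>0}$ gives one for the totally positive part of $\G$.

\begin{theorem}[{\cite[Theorems 3.2 and 3.4]{LP2}}]\label{T:LP2}
Let $i_1\cdots i_\ell$ be a reduced word for an element $w$ of the affine symmetric group. The map $(a_1,\dots,a_\ell)\mapsto e_{i_1}(a_1)\cdots e_{i_\ell}(a_\ell)$ is injective on $\R_{>0}^\ell$, and its image $E_w$ depends only on $w$. The sets $E_w$ partition the set of elements of $U_{\geq0}$ with polynomial entries and determinant $1$.
\end{theorem}

In this paper a {\it Stieltjes function} is a meromorphic function of the form
\begin{equation}\label{E:stieltjes}
h(t)=h_\infty+\frac{h_0}{t}+\sum_{x>0}\frac{h_x}{x+t},\qquad h_\infty,h_0,h_x\geq0,\qquad\sum_{x>0}\frac{h_x}{x}<\infty.
\end{equation}
It is weakly decreasing on $(0,\infty)$, and it tends to $h_\infty$ along every non-real ray.

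\subsection{The parametrization}
Let $m_k=\min(k,n-k)$. A {\it spectral datum} $\sigma$ of size $n$ consists of the following.
\begin{enumerate}
\item Multisets $\Lambda_0,\dots,\Lambda_n$ of positive numbers with $\sum_{x\in\Lambda_k}1/x<\infty$, of which $\Lambda_1,\dots,\Lambda_{n-1}$ have no repeated elements.
\item Positive numbers $\tau_0,\dots,\tau_n$ with $\tau_0=1$ and $\tau_k=\tau_{n-k}$. We put $F_k(t)=\tau_kt^{m_k}P_{\Lambda_k}(t)$.
\item For $1\leq k<n$, functions $\lambda_k,\rho_k:\Lambda_k\to\R_{>0}$ with $\sum_{x\in\Lambda_k}(\lambda_k(x)+\rho_k(x))/x<\infty$ and
\begin{equation}\label{E:weights}
\lambda_k(x)\rho_k(x)=\frac{F_{k-1}(x)F_{k+1}(x)}{F_k'(-x)^2}.
\end{equation}
\end{enumerate}
We call $\sigma$ {\it infinite} if $\Lambda_1,\dots,\Lambda_{n-1}$ are all infinite.

Let $\delta_1,\dots,\delta_n$ be the standard row vectors. Define row vectors $r_k=(r_{k1},\dots,r_{kn})$ by $r_n=\delta_n$ and
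\begin{equation}\label{E:rec}
r_k(t)=\delta_k+\frac{\tau_{k-1}}{\tau_k}\,\frac{r_{n+1-k}(0)}{t}+\sum_{x\in\Lambda_k}\frac{\rho_k(x)\,r_{k+1}(x)}{x+t},
\end{equation}
where {\it the middle term is present only when $k\leq n/2$}. By descending induction on $k$, the entries of $r_{k+1}$ are bounded on $\Lambda_k$, and those of $r_k$ are Stieltjes functions. Define $l_k$ in the same way, with $\lambda$ in place of $\rho$. Let $L(t)$ and $R(t)$ be the upper unitriangular matrices with $k$-th rows $l_k((-1)^{k-1}t)$ and $r_k((-1)^{k-1}t)$. Finally set
\begin{equation}\label{E:Phi}
\Phi(\sigma)=w_0\,L^\top DR,\qquad D=\diag(D_1,\dots,D_n),\qquad D_k(t)=(-1)^{k-1}\frac{F_k((-1)^{k-1}t)}{F_{k-1}((-1)^kt)}.
\end{equation}
We regard $\Phi(\sigma)$ as an element of $\G$ by expanding it at $t=0$.

\begin{theorem}\label{T:main}
The map $(u,\sigma,v)\mapsto u\,\Phi(\sigma)\,v$ is a bijection
$$\Un\times\{\text{infinite spectral data}\}\times\Un\longrightarrow U_{>0}.$$
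\end{theorem}

\begin{example}
Let $n=2$, $\Lambda_0=\Lambda_2=\emptyset$, $\Lambda_1=\{\pi^2j^2\mid j\geq1\}$ and $\tau_1=1$. Then $F_1=\sqrt t\sinh\sqrt t$, and \eqref{E:weights} reads $\lambda_1\rho_1=4$. The choice $\lambda_1=\rho_1=2$ gives $l_{12}=r_{12}=\coth(\sqrt t)/\sqrt t$, and
$$\Phi(\sigma)=\begin{pmatrix}l_{12}F_1&l_{12}F_1r_{12}-1/F_1\\F_1&F_1r_{12}\end{pmatrix}=\begin{pmatrix}\cosh\sqrt t&\sinh(\sqrt t)/\sqrt t\\\sqrt t\sinh\sqrt t&\cosh\sqrt t\end{pmatrix}=\exp(S).$$
\end{example}

We begin the proof with injectivity.

\begin{lemma}\label{L:unique}
Let $\sigma$ be any spectral datum, let $u,v\in\Un$, and let $X=u\,\Phi(\sigma)\,v$. Then \eqref{E:corner} holds, and $X$ determines $u$, $\sigma$ and $v$.
\end{lemma}
\begin{proof}
The expression $w_0X=(Lu^*)^\top D\,(Rv)$ is the Gauss decomposition of $w_0X$, so $X$ determines $Lu^*$, $D$ and $Rv$. The leading $k\times k$ minor of $w_0X$ is $(-1)^{k(k-1)/2}C_k$. Hence $D_k=(-1)^{k-1}C_k/C_{k-1}$, which gives \eqref{E:corner}. There is no cancellation in $C_1=F_1(t)/F_0(-t)$, so we recover $F_0$, and then every $F_k$. Since $L$ and $R$ tend to $1$ along the imaginary axis, we recover $u$ and $v$. The weights are the residues of $l_{k,k+1}$ and $r_{k,k+1}$.
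\end{proof}

\section{Pivots and Stieltjes functions}

\subsection{Pivoting}
Let $X\in\G$ and suppose $[I|J]\neq0$, where $|I|=|J|=k<n$. Define the square matrix
$$X^{I,J}(t)=\left(\frac{[I\cup i\,|\,J\cup j]}{[I|J]}\big((-1)^kt\big)\right)_{i\notin I,\ j\notin J}.$$

\begin{lemma}\label{L:pivot}
If $X$ is TNN, then $X^{I,J}$ is non-singular and is TNN up to an overall sign.
\end{lemma}
\begin{proof}
The operation $^{-c}$ fixes each $f_i(a)$, inverts constant diagonal matrices, and sends $S$ to $-S^{-1}$. By Theorem \ref{T:LP1}(1) and (2), it therefore preserves the class of non-singular matrices which are TNN up to sign. In size $1$ the same is true by Theorem \ref{T:ET}.

By Jacobi's identity, the minor of $X^{-c}$ with rows $A$ and columns $B$ is $[B^c|A^c]/\det X$ evaluated at $(-1)^nt$. So the submatrix $Y$ of $X^{-c}$ with rows $J^c$ and columns $I^c$ is non-singular, and it is TNN up to sign. Now form $Y^{-c}$ in size $n-k$. Its entries are the minors of $Y$ of size $n-k-1$, divided by $\det Y$ and evaluated at $(-1)^{n-k}t$. The same identity shows that $Y^{-c}=X^{I,J}$.
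\end{proof}

\subsection{Ratios of entries}
We give a short proof of the next lemma in the form we need; compare \cite[Theorem 1.4]{Dy}.

\begin{lemma}\label{L:ratio}
Suppose that the row $(a\ \ b)$ or the column $\binom ba$ is TNN, and that $a\neq0$. Then $b/a$ is a Stieltjes function.
\end{lemma}
\begin{proof}
We may assume $b\neq0$. Let $h=b/a$ and $y\geq0$. Multiplying by the $2\times2$ matrices $e_1(y)$ and $e_2(y)$ shows that $b+ya$ and $a+ytb$ are TNN. They are non-zero, so they have no zeroes outside $(-\infty,0]$. It follows that $h(t)>0$ at each $t>0$ which is not a pole of $a$ or $b$. It also follows that on the upper half-plane, $h$ and $th$ are holomorphic and omit $(-\infty,0]$.

The principal arguments $\Arg h$ and $\Arg(th)$ are thus bounded harmonic functions on the upper half-plane. We have $\Arg(th)=\Arg t+\Arg h$, since this holds near a point of the positive axis. Therefore $\Arg h<\pi-\Arg t$. So $\limsup\Arg h\leq0$ at every point of the negative axis, and at all but countably many points of the positive axis. By the maximum principle for bounded harmonic functions, $\Arg h\leq0$, and so $\operatorname{Im}h\leq0$.

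In particular the poles of $h$ are simple, and $h$ changes sign at each of them. Hence there are none on $(0,\infty)$. A function which is holomorphic off $(-\infty,0]$, nonnegative on $(0,\infty)$, and has $\operatorname{Im}h\leq0$ on the upper half-plane is of the form $h_\infty+\int_{[0,\infty)}d\nu(x)/(x+t)$, with $h_\infty\geq0$ and $\nu$ a positive measure \cite{KK1}. As $h$ is meromorphic, this is \eqref{E:stieltjes}.
\end{proof}

\subsection{Two consecutive pivots}
Let $Y=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be non-singular and TNN, with $c\neq0$. By Lemma \ref{L:pivot}, $g(t)=(\det Y/c)(-t)$ is TNN up to sign. By Theorem \ref{T:ET} we may write
$$c(t)=c_0\,t^pe^{\gamma t}\frac{P(t)}{Q(-t)},\qquad g(t)=g_0\,t^{\tilde p}e^{\tilde\gamma t}\frac{\tilde P(t)}{\tilde Q(-t)},$$
with $\gamma,\tilde\gamma\geq0$ and canonical products $P,Q,\tilde P,\tilde Q$.

\begin{lemma}\label{L:two}\
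\begin{enumerate}
\item We have $\tilde Q=P$. The zeroes of $P$ are simple, and $ad$ does not vanish at them.
\item We have $\gamma=\tilde\gamma=0$.
\item If $P$ is a polynomial, then so are $Q$ and $\tilde P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both $Y$ and $Y^{-c}=KY^{-1}K$ are TNN up to sign, so both are holomorphic on $(-\infty,0)$. Thus $\det Y=c(t)g(-t)$ has neither zeroes nor poles there, which says that $\tilde Q=P$. At a zero of $P$ we have $ad=\det Y\neq0$. That zero is simple because $d/c$ is a Stieltjes function. This proves (1).

The row $(a+c\ \ b+d)$ of $e_1(1)Y$ is TNN. So by Lemma \ref{L:ratio} every quotient on the right of
$$\frac{\det Y}{c^2}=\frac ac\cdot\frac dc+\frac dc-\frac{b+d}{a+c}\Big(1+\frac ac\Big)$$
is a Stieltjes function. The left side is a constant multiple of
\begin{equation}\label{E:bounded}
t^{\tilde p-p}\,e^{-(\gamma+\tilde\gamma)t}\,\frac{\tilde P(-t)\,Q(-t)}{P(t)^2},
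\end{equation}
which is therefore bounded at infinity along each non-real ray. For $z$ on such a ray, $\big|\log|1+z|\big|$ is at most a constant times $\log(1+|z|)$. So the logarithm of the modulus of a canonical product is $o(|t|)$ there. The ray $\Arg t=3\pi/4$ now gives $\gamma+\tilde\gamma\leq0$, proving (2).

For (3), use \eqref{E:bounded} on the imaginary axis, where $|P_\Lambda(iy)|^2=\prod_{x\in\Lambda}(1+y^2/x^2)$. This is at least $1$, and it grows faster than every power of $y$ if $\Lambda$ is infinite.
\end{proof}

\section{From matrices to spectral data}\label{sec:direct}

For $X\in U_{\geq0}$ and $0\leq k\leq n/2$, let $\tau_k(X)=\Delta_{I_k,\{n+1,\dots,n+k\}}(X)$. These minors are positive when $X\in U_{>0}$.

\begin{proposition}\label{P:direct}
Let $X\in U_{\geq0}$ satisfy $\tau_k(X)>0$ for all $k\leq n/2$. Then $X=u\,\Phi(\sigma)\,v$ for some spectral datum $\sigma$ and some $u,v\in\Un$. If $X\in U_{>0}$ then $\sigma$ is infinite.
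\end{proposition}

The proof occupies this section. Fix such an $X$, and set $\tau_k=\tau_{n-k}=\tau_k(X)$ for $k\leq n/2$.

\subsection{Behavior at the origin}
Define row vectors $\tilde r_k$ by $\tilde r_{kj}=0$ for $j<k$, and
$$\tilde r_{kj}(t)=\frac{[I_k\,|\,J_{k-1}\cup j]}{C_k}\big((-1)^{k-1}t\big)\qquad\text{for }j\geq k.$$
The next lemma shows in particular that $C_k\neq0$.

\begin{lemma}\label{L:origin}
We have $C_k((-1)^{k-1}t)=\tau_kt^{m_k}(1+O(t))$. For $k>n/2$ the vector $\tilde r_k$ is holomorphic at $0$. For $k\leq n/2$ its principal part at $0$ is $(\tau_{k-1}/\tau_k)\,\tilde r_{n+1-k}(0)/t$.
\end{lemma}
\begin{proof}
Let $J\subset J_n$ have $k$ elements, $p$ of which are at most $n-k$. Let $J^+$ be obtained by adding $n$ to these $p$ elements. For $i\in I_k$ and $j\leq n-k$ we have $X_{ij}(t)=x_{i,j+n}t+O(t^2)$. Moving the $p$ columns to the right end costs the sign $(-1)^{p(k-p)}=(-1)^{p(k-1)}$. Hence
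\begin{equation}\label{E:leading}
[I_k|J]\big((-1)^{k-1}t\big)=t^p\big(\Delta_{I_k,J^+}(X)+O(t)\big).
\end{equation}
Let $\theta_k$ be the row vector with entries $\theta_{kj}=\Delta_{I_k,\{j,n+1,\dots,n+k-1\}}(X)$. These vanish for $j\leq n-k$.

Suppose $k\leq n/2$. Taking $J=J_k$ gives the claim about $C_k$. For $J=J_{k-1}\cup j$ with $j>k$, we have $p=k$ if $j\leq n-k$. Otherwise $p=k-1$, and the minor on the right of \eqref{E:leading} is $\theta_{kj}$. So the principal part of $\tilde r_k$ is $\theta_k/(\tau_kt)$.

Now suppose $k'=n+1-k>n/2$, so that $k\leq k'$ and $I_{k'}=\{k,\dots,n\}$. Apply \eqref{E:leading} in size $k'$ to $J=J_{k'-1}\cup j$, where $j\geq k'$. Then $p=k-1=m_{k'}$, and
$$J^+=\{k,\dots,k'-1\}\cup\{j\}\cup\{n+1,\dots,n+k-1\}.$$
Since the unfolding is unitriangular, the common initial rows and columns $k,\dots,k'-1$ can be deleted, and the minor equals $\theta_{kj}$. For the same reason $\theta_{kk'}=\tau_{k-1}=\tau_{k'}$. This gives the claim about $C_{k'}$, and shows that $\tilde r_{k'}(0)=\theta_k/\tau_{k-1}$.
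\end{proof}

Since no $C_k$ vanishes, there is a Gauss decomposition $w_0X=\tilde L^\top\tilde D\tilde R$, with $\tilde L,\tilde R$ upper unitriangular. The diagonal entries of $\tilde D$ are $(-1)^{k-1}C_k/C_{k-1}$, and the $k$-th row of $\tilde R$ is $\tilde r_k((-1)^{k-1}t)$. Write the $k$-th row of $\tilde L$ as $\tilde l_k((-1)^{k-1}t)$.

\subsection{Zeroes and poles}
Let $X^{(k)}=\pm X^{I_{k-1},J_{k-1}}$, with the sign chosen to make it TNN. Its lower left entry is
$$\pi_k(t)=\pm(C_k/C_{k-1})\big((-1)^{k-1}t\big).$$
Fix $k<n$. Denote the last row of $X^{(k)}$ by $(c_k,\dots,c_n)$, and the row above it by $(a_k,\dots,a_n)$. Then
$$c_k=\pi_k,\qquad\tilde r_{kj}=c_j/c_k,\qquad\tilde l_{k,k+1}=a_k/c_k.$$
By Lemma \ref{L:ratio} these quotients are Stieltjes functions. For $j>k$, the Desnanot--Jacobi identity gives
\begin{equation}\label{E:DJ}
(a_kc_j-a_jc_k)(t)=\frac{[I_{k+1}\,|\,J_k\cup j]}{C_{k-1}}\big((-1)^{k-1}t\big).
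\end{equation}
Taking $j=k+1$, we see that the lower left $2\times2$ block $Y_k$ of $X^{(k)}$ is non-singular, and that $(\det Y_k/c_k)(-t)=\pm\pi_{k+1}(t)$.

Apply Lemma \ref{L:two} to $Y_1,\dots,Y_{n-1}$. We obtain multisets $\Lambda_0,\dots,\Lambda_n$, with no repetitions in $\Lambda_1,\dots,\Lambda_{n-1}$, such that $\pi_k$ is a monomial times $P_{\Lambda_k}(t)/P_{\Lambda_{k-1}}(-t)$ for $1\leq k\leq n$. Define $F_k$ as in Section \ref{sec:data}. The product $C_k(t)=\pm\prod_{j\leq k}\pi_j((-1)^{j-1}t)$ telescopes, and Lemma \ref{L:origin} identifies the monomial. So \eqref{E:corner} holds, and $\tilde D$ is the matrix $D$ of \eqref{E:Phi}.

Suppose one of $\Lambda_1,\dots,\Lambda_{n-1}$ is finite. Repeated use of Lemma \ref{L:two}(3) shows that $\Lambda_1$ and $\Lambda_0$ are finite, so that $X_{n1}=C_1$ is rational. Its coefficients then eventually satisfy a linear recurrence. Hence its Toeplitz matrix has vanishing minors lying entirely above the diagonal of $X$, and $X\notin U_{>0}$. This gives the last assertion of Proposition \ref{P:direct}.

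\subsection{Residues}
For $x\in\Lambda_k$, let $\lambda_k(x)$ and $\rho_k(x)$ be the residues of $\tilde l_{k,k+1}$ and $\tilde r_{k,k+1}$ at $-x$:
$$\lambda_k(x)=a_k(-x)/c_k'(-x),\qquad\rho_k(x)=c_{k+1}(-x)/c_k'(-x).$$
They are non-zero by Lemma \ref{L:two}(1). Being residues of Stieltjes functions, they are positive and satisfy $\sum_x(\lambda_k(x)+\rho_k(x))/x<\infty$. Their product is the coefficient of $(t+x)^{-2}$ in
$$\frac{\det Y_k}{c_k^2}=\frac{C_{k-1}C_{k+1}}{C_k^2}\big((-1)^{k-1}t\big)=\frac{F_{k-1}(-t)F_{k+1}(-t)}{F_k(t)^2}.$$
This is \eqref{E:weights}. We have thus constructed a spectral datum $\sigma$.

By \eqref{E:DJ}, for $j>k$ we have
$$\tilde r_{k+1,j}(-t)=\frac{a_kc_j-a_jc_k}{a_kc_{k+1}-a_{k+1}c_k}(t).$$
At $t=-x$ we have $c_k=0$ and $a_kc_{k+1}\neq0$, so $\tilde r_{k+1,j}(x)=c_j(-x)/c_{k+1}(-x)$. Hence the residue of $\tilde r_k$ at $-x$ is $\rho_k(x)\tilde r_{k+1}(x)$. There are no other poles on $(-\infty,0)$, since the $c_j$ are holomorphic there. Together with Lemma \ref{L:origin} and \eqref{E:stieltjes}, this shows that the vectors $\tilde r_k$ satisfy \eqref{E:rec}, with $\delta_k$ replaced by the limit $v_k$ of $\tilde r_k$ along the imaginary axis.

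Let $v$ be the upper unitriangular matrix with rows $v_k$. The recursion is linear, so $\tilde r_k=r_kv$ by descending induction. Thus $\tilde R=Rv$.

\subsection{The constant factors}
\begin{lemma}
The matrix $v$ is TNN.
\end{lemma}
\begin{proof}
The minor of $\tilde R$ with rows $J_k$ and columns $J$ is $[I_k|J]/C_k$. Along the imaginary axis it tends to the corresponding minor of $v$. We show by induction on $|J\setminus J_k|$ that this limit is nonnegative.

We may assume that $[I_k|J]\neq0$ and that there is some $j\in J\setminus J_k$. By basis exchange there is $j'\in J_k\setminus J$ with $[I_k|J']\neq0$, where $J'=(J\setminus j)\cup j'$. There is also $i\in I_k$ with $[I_k\setminus i\,|\,J\setminus j]\neq0$. Consider the entries of $X^{I_k\setminus i,\,J\setminus j}$ in row $i$ and columns $j'<j$. By Lemmata \ref{L:pivot} and \ref{L:ratio}, their ratio $[I_k|J]/[I_k|J']$ is a Stieltjes function of $(-1)^{k-1}t$. So it has a finite nonnegative limit, and this completes the induction.

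A minor of $v$ with rows $\{i,\dots,k\}$ and columns $J$ is zero if $J$ meets $J_{i-1}$. Otherwise it equals the minor with rows $J_k$ and columns $J_{i-1}\cup J$. So all minors of $v$ with consecutive rows are nonnegative. A non-singular matrix with this property is TNN \cite[Theorem 2.1]{A}.
\end{proof}

Finally, $w_0X^*=(w_0X)^\top$ and $\tau_k(X^*)=\tau_k(X)$. So the same arguments applied to $X^*$ give $\tilde L=Lu^*$ with $u\in\Un$. Then $w_0X=(Lu^*)^\top D(Rv)$, that is, $X=u\,\Phi(\sigma)\,v$. This proves Proposition \ref{P:direct}.

\section{From spectral data to matrices}\label{sec:inverse}

\subsection{A Bruhat cell at infinity}
Let $\mathcal O=\R[[t^{-1}]]$, and let $B_-\subset GL_n(\mathcal O)$ consist of the matrices which are lower triangular at $t=\infty$. Identify the affine symmetric group with the monomial matrices of constant determinant whose non-zero entries are powers of $t$. The double cosets $B_-wB_-$ are pairwise disjoint, and $B_-wB_-s_iB_-=B_-ws_iB_-$ when $\ell(ws_i)>\ell(w)$ \cite{IM}. Since $e_i(a)\in B_-s_iB_-$ for $a\neq0$, we have
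\begin{equation}\label{E:cell}
E_w\subset B_-wB_-.
\end{equation}

For a positive integer $q$, put
$$\beta_k=q(n+1-2k),\qquad w=w_0\diag(t^{\beta_1},\dots,t^{\beta_n}),\qquad\nu_k=qk(n-k)-m_k.$$
Note that $\beta_1+\dots+\beta_k=\nu_k+m_k$. Let $\Sigma_q$ be the set of spectral data with $|\Lambda_k|=\nu_k$ for $0\leq k\leq n$; in particular $\Lambda_0=\Lambda_n=\emptyset$. As coordinates on $\Sigma_q$ take the points of each $\Lambda_k$ in increasing order, their weights $\lambda_k(x)$, and $\tau_1,\dots,\tau_{\lfloor n/2\rfloor}$. They identify $\Sigma_q$ with a convex open subset of a Euclidean space of dimension $2\sum_k\nu_k+\lfloor n/2\rfloor$.

This dimension equals $\ell(w)$. Indeed, an affine permutation $\pi$ has length
$$\sum_{1\leq a<b\leq n}\big|\lfloor(\pi(b)-\pi(a))/n\rfloor\big|$$
by \cite[Section 8.3]{BB}. The unfolding of $w$ is the permutation matrix of $n+1-k\mapsto k+n\beta_k$. Using $\sum_km_k=\lfloor n^2/4\rfloor$, we get
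\begin{equation}\label{E:dim}
\ell(w)=\sum_{i<j}(\beta_i-\beta_j-1)=2\sum_k(\nu_k+m_k)-\binom n2=2\sum_k\nu_k+\lfloor n/2\rfloor.
\end{equation}

\begin{lemma}\label{L:bruhat}
A matrix $X\in GL_n(\R(t))$ lies in $B_-wB_-$ if and only if $w_0X$ has a Gauss decomposition in which the unitriangular factors tend to $1$ at $t=\infty$, and the diagonal entries have degrees $\beta_1,\dots,\beta_n$.
\end{lemma}
\begin{proof}
Let $\mathcal L$, $\mathcal H$, $\mathcal V$ be the groups of lower unitriangular, diagonal, and upper unitriangular elements of $B_-$. The elements of $\mathcal V$ are congruent to $1$ modulo $t^{-1}$, and $B_-=\mathcal{VHL}=\mathcal{LHV}$. We have $w^2=1$, and $w\mathcal Lw\subset\mathcal V$ because the $\beta_k$ are strictly decreasing. Hence $B_-wB_-=\mathcal VwB_-=\mathcal Vw\mathcal{HV}$. Now multiply by $w_0$ on the left.
\end{proof}

\subsection{Finite products of Chevalley generators}

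\begin{proposition}\label{P:finite}
For all sufficiently large $q$ we have $\Phi(\Sigma_q)=E_w$.
\end{proposition}
\begin{proof}
We first check that all $\tau_k(X)$ are positive on $E_w$ when $q$ is large. These minors involve only indices from one interval of $n$ consecutive integers. So they are positive for the totally positive elements of the copy of $\Un$ on that interval. Such elements are products of Chevalley generators along a fixed word, with arbitrary positive parameters. By the Cauchy--Binet formula, inserting further generators does not decrease any minor. Finally, a reduced word which omits some letter has length at most $\binom n2$, so every sufficiently long reduced word contains the fixed word as a subword.

Now let $X\in E_w$, and write $X=u\,\Phi(\sigma)\,v$ by Proposition \ref{P:direct}. Since $X$ is polynomial, \eqref{E:corner} shows that $\Lambda_0=\emptyset$ and that every $F_k$ is a polynomial. By \eqref{E:cell} and Lemma \ref{L:bruhat}, we have $u=v=1$ and $\deg F_k=\beta_1+\dots+\beta_k$. Thus $\sigma\in\Sigma_q$.

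Using Theorem \ref{T:LP2} we obtain an injective map $\R_{>0}^{\ell(w)}\to E_w\to\Sigma_q$, whose image is $\Sigma^+=\Sigma_q\cap\Phi^{-1}(E_w)$ by Lemma \ref{L:unique}. This map is continuous, because the coordinates of $\sigma$ are minors of the unfolding, simple roots of polynomials of constant degree, and residues at these roots. By \eqref{E:dim} and invariance of domain, $\Sigma^+$ is open. It is clearly non-empty.

Let $\sigma\in\Sigma_q$ be a limit of points of $\Sigma^+$. The Laurent coefficients of $\Phi$ are continuous on $\Sigma_q$, and the entries of matrices in $E_w$ have bounded degree. So $\Phi(\sigma)$ lies in $U_{\geq0}$, is polynomial, and has determinant $1$. By Theorem \ref{T:LP2} it lies in some $E_{w'}$. But $\Phi(\sigma)\in B_-wB_-$ by Lemma \ref{L:bruhat}, so $w'=w$ by \eqref{E:cell}. Thus $\Sigma^+$ is also closed. Since $\Sigma_q$ is connected, $\Sigma^+=\Sigma_q$.
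\end{proof}

\subsection{Adding zeroes and poles}
To allow non-empty $\Lambda_0$ and $\Lambda_n$, we pass to size $n+2$. Let $\hat\nu_k$ denote the numbers $\nu_k$ for that size.

\begin{lemma}\label{L:ends}
Let $q$ be sufficiently large. Suppose $\sigma$ is a spectral datum of size $n$ with $|\Lambda_k|=\hat\nu_{k+1}$ for $0<k<n$, and $|\Lambda_k|\leq\hat\nu_{k+1}$ for $k=0,n$. Then $\Phi(\sigma)\in U_{\geq0}$.
\end{lemma}
\begin{proof}
Fix $\Lambda_1,\dots,\Lambda_{n-1}$, the $\tau_k$ and the $\lambda_k$. Then $\Phi(\sigma)$ depends continuously on the polynomials $F_0$ and $F_n$. Since points may collide or tend to infinity, it is enough to treat the case that $\Lambda_0$ and $\Lambda_n$ have the maximal size and no repeated elements.

Define a spectral datum $\hat\sigma$ of size $n+2$ as follows. Let $\hat F_0=\hat F_{n+2}=1$, and $\hat F_{k+1}(t)=tF_k(t)$ for $0\leq k\leq n$. Thus $\hat\Lambda_{k+1}=\Lambda_k$ and $\hat\tau_{k+1}=\tau_k$. On $\Lambda_1,\dots,\Lambda_{n-1}$ keep the weights of $\sigma$; relation \eqref{E:weights} still holds, because the factors $x^2$ cancel. On $\Lambda_0$ and $\Lambda_n$ choose any weights satisfying \eqref{E:weights}. By Proposition \ref{P:finite}, $\hat X=\Phi(\hat\sigma)$ is a product of Chevalley generators.

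Deleting the first and last entries of $\hat r_{k+1}$ turns the recursion \eqref{E:rec} for $\hat\sigma$ into the one for $\sigma$, and likewise for $\hat l_{k+1}$. Also $\hat D_{k+1}(t)=D_k(-t)$. So the central $n\times n$ blocks of $\hat L,\hat D,\hat R$ are $L(-t),D(-t),R(-t)$. One step of Gaussian elimination in $\hat L^\top\hat D\hat R$ therefore gives
$$\Phi(\sigma)_{ij}(-t)=\hat X_{i+1,j+1}(t)-\frac{\hat X_{i+1,1}(t)\,\hat X_{n+2,j+1}(t)}{\hat X_{n+2,1}(t)}\qquad(1\leq i,j\leq n).$$
Hence $-\Phi(\sigma)$ is a submatrix of $\hat X^{\{n+2\},\{1\}}$, and $\Phi(\sigma)$ is TNN up to sign by Lemma \ref{L:pivot}. Both factors in the numerator above vanish at $t=0$, while $\hat X_{n+2,1}=tF_0(t)$ has a simple zero. So $\Phi(\sigma)$ is holomorphic at $0$, and its value there is the central block of $\hat X(0)$. This block is upper unitriangular, so $\Phi(\sigma)\in U_{\geq0}$.
\end{proof}

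\subsection{Truncation}

\begin{proposition}\label{P:inverse}
If $\sigma$ is an infinite spectral datum, then $\Phi(\sigma)\in U_{\geq0}$. If moreover $\Lambda_0=\Lambda_n=\emptyset$, then $\Phi(\sigma)$ is a limit of finite products of Chevalley generators.
\end{proposition}
\begin{proof}
Define $\sigma^{(q)}$ by keeping only the $\hat\nu_{k+1}$ smallest points of each $\Lambda_k$, or all points if there are fewer. Keep the $\tau_k$ and the weights $\lambda_k(x)$, and define $\rho_k^{(q)}(x)$ by \eqref{E:weights}. Give the discarded points weight $0$ on both sides.

Let $x\in\Lambda_k$ be a point which is kept, where $0<k<n$. The factors omitted from $F_{k\pm1}(x)$ have the form $1+x/y>1$. The factors omitted from $F_k'(-x)$ have the form $1-x/y$ with $y>x$, so they lie in $(0,1)$. Hence $\rho_k^{(q)}(x)\leq\rho_k(x)$. Moreover $\rho_k^{(q)}(x)\to\rho_k(x)$ as $q\to\infty$.

By descending induction on $k$ and dominated convergence in \eqref{E:rec}, we have $0\leq r_k^{(q)}(x)\leq r_k(x)$ and $r_k^{(q)}(x)\to r_k(x)$ entrywise. This holds for all $x>0$, and also for $x=0$ if $k>n/2$. By dominated convergence again, the Laurent coefficients of $r_k^{(q)}$ at $0$ converge to those of $r_k$. The same holds for $l_k$ and $D_k$, and the orders of the poles at $0$ are bounded. So $\Phi(\sigma^{(q)})\to\Phi(\sigma)$, and the first claim follows from Lemma \ref{L:ends}.

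For the second claim, truncate to $\nu_k$ points instead, and use Proposition \ref{P:finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\sigma$ be infinite and let $u,v\in\Un$. By Proposition \ref{P:inverse}, $X=u\,\Phi(\sigma)\,v$ lies in $U_{\geq0}$. By \eqref{E:corner}, $X_{n1}$ has infinitely many zeroes, so $X\in U_{>0}$ by Theorem \ref{T:LP1}(3). The map is injective by Lemma \ref{L:unique}, and surjective by Proposition \ref{P:direct}.
\end{proof}

\begin{corollary}
Let $F_0,\dots,F_n$ be as in Section \ref{sec:data}, with $\Lambda_1,\dots,\Lambda_{n-1}$ infinite. There is an $X\in U_{>0}$ with corner minors \eqref{E:corner} if and only if
$$\sum_{x\in\Lambda_k}\frac{\sqrt{F_{k-1}(x)F_{k+1}(x)}}{x\,|F_k'(-x)|}<\infty\qquad\text{for }1\leq k<n.$$
\end{corollary}
\begin{proof}
Subject to \eqref{E:weights}, the sum $\lambda_k(x)+\rho_k(x)$ is smallest when $\lambda_k(x)=\rho_k(x)$.
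\end{proof}

\section{Doubly entire and regular matrices}\label{sec:entire}

\subsection{Product integrals}
Let $h=(h_i)_{i\in\Z/n\Z}$ be nonnegative measurable functions on $[0,T]$ with $\sum_ih_i=1$. The {\it product integral} $\Pi(h)$ is the value at $s=T$ of the solution of $Y'=Y\sum_ih_i(s)\xi_i$ with $Y(0)=1$. Explicitly, its unfolding is upper unitriangular, with entries
\begin{equation}\label{E:iterated}
x_{i,j}=\int_{0<s_i<\dots<s_{j-1}<T}h_i(s_i)\cdots h_{j-1}(s_{j-1})\,ds_i\cdots ds_{j-1}\qquad(i<j).
\end{equation}
In particular $T=\sum_{i=1}^nx_{i,i+1}$. The finite products of Chevalley generators are the $\Pi(h)$ for which the $h_i$ are step functions with values in $\{0,1\}$.

\begin{theorem}\label{T:integral}
For $n\geq2$ and $X\in\G$, the following are equivalent.
\begin{enumerate}
\item $X$ lies in $U_{\geq0}$ and is doubly entire.
\item $X$ is a limit of finite products of Chevalley generators $e_i(a)$ with $a\geq0$.
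\item $X=\Pi(h)$ for some $T$ and $h$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (1). If $X\notin U_{>0}$, then by Theorem \ref{T:LP1}(3) the entries of $X^{\pm1}$ are rational and entire, hence polynomial. Then $\det X=1$, and Theorem \ref{T:LP2} gives (2). If $X=u\,\Phi(\sigma)\,v\in U_{>0}$, then $\Lambda_0=\emptyset$ because $C_1$ is entire, and $\Lambda_n=\emptyset$ because $C_n=\det X$ has no zeroes. Now Proposition \ref{P:inverse} gives (2), since $u$ and $v$ are finite products of Chevalley generators.

Extend the functions $h_i$ by zero to $[0,\infty)$. Suppose $h^{(m)}\to h$ weak-$*$ in $L^\infty$, with uniformly bounded supports. The integrands in \eqref{E:iterated} are uniformly bounded, and their integrals over boxes converge. Hence $\Pi(h^{(m)})\to\Pi(h)$.

Assume (2), say $X=\lim\Pi(h^{(m)})$. The lengths $T_m$ converge to $T=\sum_{i=1}^nx_{i,i+1}$. So a subsequence of the $h^{(m)}$ has a weak-$*$ limit $h$. The $h_i$ are nonnegative, their sum is the indicator function of $[0,T]$, and $X=\Pi(h)$. This gives (3).

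Assume (3). Divide $[0,T]$ into short intervals, and replace $h$ on each of them by the indicator functions of $n$ consecutive subintervals of lengths $\int h_i$. These step functions converge weak-$*$ to $h$. So $X$ is a limit as in (2), and therefore $X\in U_{\geq0}$ and $\det X=1$. By \eqref{E:iterated} we have $x_{i,j}\leq T^{j-i}/(j-i)!$. Hence $X$ is entire, and so is its adjugate $X^{-1}$.
\end{proof}

Combining this with \eqref{E:canon}, we obtain the following.

\begin{corollary}\label{C:canon}
For $n\geq2$, the elements of $U_{\geq0}$ are exactly the matrices
$$\prod_{i=1}^\infty N(\mathbf a^{(i)})\cdot\Pi(h)\cdot\prod_{i=-\infty}^{-1}M(\mathbf b^{(i)}),$$
where each whirl and curl is non-degenerate or the identity, and their parameters have a finite sum. The three factors are unique.
\end{corollary}

\begin{remark}
The introduction and Lemma 8.4 of \cite{LP1} describe the middle factor as the exponential of an entire matrix. This is not always possible, and \cite[Theorem 8.3]{LP1} does not depend on it. For $n=2$, the matrix $e_1(1)e_2(1)$ has determinant $1$ and trace $2+t$. If it were $\exp B(t)$ with $B$ entire, then the trace of $B$ would be a constant in $2\pi i\Z$. We would get $2+t=\pm2\cosh\sqrt{\varphi(t)}$ for a non-constant entire $\varphi$. By Picard's theorem the right side has infinitely many zeroes, a contradiction.
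\end{remark}

Conjecture 11.1 of \cite{LP1} predicts that for a TNN matrix $X(t)$, the minors of odd size have nonnegative coefficients and those of even size have alternating coefficients. Poles must be excluded here, since for $n=2$ one has $\det N(1,1)=1/(1-t)$.

\begin{corollary}
Let $X\in U_{\geq0}$ be entire and let $|I|=|J|=k$. Then $[I|J]((-1)^{k-1}t)$ has nonnegative coefficients.
\end{corollary}
\begin{proof}
The unfolding of $X$ dominates each curl in Corollary \ref{C:canon} entrywise, and a non-degenerate curl is not entire. So no such curl occurs, and $X$ is a limit of finite products of Chevalley generators and whirls. For these products the statement is \cite[Corollaries 3.6 and 5.6]{LP1}.
\end{proof}

\subsection{Regular matrices}
For $X\in U_{\geq0}$ which is not polynomial, the limits
$$\epsilon_i=\lim_{j\to\infty}\frac{x_{i,j}}{x_{i+1,j}},\qquad\mu_i=\lim_{j\to-\infty}\frac{x_{j,i+1}}{x_{j,i}}$$
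exist, and $X=N(\epsilon_1,\dots,\epsilon_n)X'$ with $X'\in U_{\geq0}$ \cite[Lemmata 5.2 and 5.3]{LP1}. Applying this to $X^*$ gives $X=X''N(\mu_1,\dots,\mu_n)$ with $X''\in U_{\geq0}$. A matrix $X\in U_{\geq0}$ is {\it regular} if it is the identity, or if it is doubly entire, is not polynomial, and has $\epsilon_i=\mu_i=0$ for all $i$.

\begin{theorem}\label{T:regular}
The map $\Phi$ is a bijection onto the regular matrices other than the identity, from the infinite spectral data with $\Lambda_0=\Lambda_n=\emptyset$ and
$$\sum_{x\in\Lambda_1}\lambda_1(x)\,l_{2n}(x)=\sum_{x\in\Lambda_1}\rho_1(x)\,r_{2n}(x)=\infty.$$
\end{theorem}
\begin{proof}
A regular $X\neq1$ is not rational, so $X=u\,\Phi(\sigma)\,v\in U_{>0}$. By Theorem \ref{T:integral} and its proof, such a matrix is doubly entire exactly when $\Lambda_0=\Lambda_n=\emptyset$. Assume this. The operation $^*$ exchanges the $\lambda$'s with the $\rho$'s, and the $\epsilon$'s with the $\mu$'s. So it suffices to show that all $\mu_i$ vanish if and only if $v=1$ and the second series diverges.

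If $v\neq1$ then $X=X'e_i(a)$ for some $X'\in U_{\geq0}$ and $a>0$, and so $\mu_i\geq a$. Suppose then that $v=1$. The entire functions $X_{n1}/t$ and $X_{nn}$ have positive coefficients, whose ratios tend to $\mu_n$. Hence
$$\frac1{\mu_n}=\lim_{t\to+\infty}\frac{tX_{nn}(t)}{X_{n1}(t)}=\lim_{t\to+\infty}t\,r_{1n}(t)=\frac1{\tau_1}+\sum_{x\in\Lambda_1}\rho_1(x)\,r_{2n}(x).$$
So the series diverges exactly when $\mu_n=0$. In that case $N(\mu_1,\dots,\mu_n)\in\Un$. The matrix $X''$ above is not rational, so $X''=u''\Phi(\sigma'')v''\in U_{>0}$. The uniqueness in Theorem \ref{T:main} gives $v''N(\mu_1,\dots,\mu_n)=1$, which forces every $\mu_i$ to vanish.
\end{proof}

\section{Some open problems}

\noindent{\sc From Sections \ref{sec:direct} and \ref{sec:inverse}.}

\begin{problem}
Express the parameters of $XY$ in terms of those of $X$ and $Y$.
\end{problem}

\begin{problem}
The exponents in \eqref{E:weights} are, up to sign, the entries of the Cartan matrix of type $A$. Extend Theorem \ref{T:main} to loop groups of other types.
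\end{problem}

\medskip
\noindent{\sc From Section \ref{sec:entire}.}
Unlike the spectral datum, the function $h$ need not be determined by $\Pi(h)$. For $n=2$ it is determined, by de Branges' uniqueness theorem for canonical systems \cite{dB}. For $n\geq3$ the braid relations among Chevalley generators give different $h$ with the same product integral.

\begin{problem}
Describe the fibers of $h\mapsto\Pi(h)$ for $n\geq3$.
\end{problem}

\end{document}
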